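\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\pa}{\partial}
\newcommand{\ep}{\epsilon}
\newcommand{\al}{\alpha}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\bu}{\mathbf u}
\newcommand{\cL}{\mathcal L}
\newcommand{\cK}{\mathcal K}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cS}{\mathcal S}
\newcommand{\cN}{\mathcal N}
\newcommand{\cH}{\mathcal H}
\newcommand{\jp}[1]{\langle #1\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title[Permanent transition for 3-D Poiseuille flow]{Travelling waves and permanent transition at the scale $Re^{-3/2}$ for 3-D plane Poiseuille flow}
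\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the 3-D Navier--Stokes equations near plane Poiseuille flow in $\T\times[-1,1]\times\T$, with no-slip walls and large Reynolds number $Re=\nu^{-1}$. We construct exact, unforced travelling waves at distance $\nu^{1/2}$ from the laminar flow in $H^2$. They consist of rolls of size $\nu^{3/2}$, a streak of size $\nu^{1/2}$ and a wave of size $\nu^{5/4}$, which sustain each other. We then show that these states can be reached at the amplitude predicted by Chapman. For every $N$, an initial perturbation of size $C\nu^{3/2}$ in $H^N$, helped by a force smaller than $\nu^N$ that is switched off after a finite time, turns into one of the travelling waves and never decays.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A laminar flow can be linearly stable and still give way to very small disturbances at high Reynolds number. The explanation going back to Kelvin is that its basin of attraction shrinks as the viscosity tends to zero. Stability theorems bound this basin from below. To bound it from above, one must find small perturbations that never decay, and this requires a motion that sustains itself. We construct such a motion near plane Poiseuille flow, together with a path that leads to it.

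\subsection{Transition threshold problem}

Trefethen et al.\ \cite{TTRD} asked for the exponent $\gamma$ such that the smallest perturbations causing transition have size $Re^{-\gamma}$; see \cite{BGM} for a mathematical formulation. For plane Poiseuille flow, Chapman's formal analysis \cite{Ch} gives $\gamma=\frac32$. Rolls of size $\nu^{3/2}$ lift up a streak of size $\nu^{1/2}$, which is large enough to be unstable. Chen, Ding, Lin and Zhang \cite{CDLZ} proved that all perturbations of size $c\nu^{7/4}$ in $H^4$ decay, and conjectured that $\frac32$ is the true exponent.

There are two kinds of results in the opposite direction. Chen, Masmoudi, Wei and Zhang \cite{CMWZ} show that their exponent $1$ for the pipe is sharp for an order-one departure from the laminar flow. Their solutions eventually return to it. Bian, Grenier, Iooss and Yang \cite{BGIY} define the \emph{turbulence threshold} by the failure to return. With computer assistance they construct non-laminar states for Couette and pipe flow, whose cells shrink with $\nu$. They also ask whether their Couette states can be reached from data much smaller than the states themselves. The table lists these results.

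\begin{center}
\begin{tabular}{|l|l|l|}
\hline
3-D flow & All perturbations decay & Some perturbation does not decay\\ \hline
Plane Couette & $c\nu$ in $H^2$ \cite{CWZ} & $C\nu^{1/2}$ in $L^2$ \cite{BGIY}\\ \hline
Pipe Poiseuille & $c\nu$ in $H^2$ \cite{CMWZ} & $C\nu$ in $L^2$ \cite{BGIY}\\ \hline
Plane Poiseuille & $c\nu^{7/4}$ in $H^4$ \cite{CDLZ} & $C\nu^{1/2}$ in $H^2$ (Theorem \ref{thm1})\\
 & & $C\nu^{3/2}$ in $H^N$, force $\nu^N$ (Theorem \ref{thm2})\\ \hline
\end{tabular}
\end{center}

Two-dimensional travelling waves also bifurcate from the neutral curve of plane Poiseuille flow \cite{LWZ}. Their wavelength tends to infinity with $Re$, so they do not fit in a fixed box.

\subsection{Main results}

Let $\bu$ be the perturbation of $(1-y^2,0,0)$ in $\T\times[-1,1]\times\T$, with the mean pressure gradient held fixed. It solves
\begin{equation}\label{NS}
\left\{\begin{aligned}
&\pa_t\bu-\nu\Delta\bu+(1-y^2)\pa_x\bu-2y\,\bu_2e_1+\bu\cdot\nabla\bu+\nabla p=f,\\
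&\dv\bu=0,\qquad \bu|_{y=\pm1}=0,\qquad \bu|_{t=0}=\bu_0 .
\end{aligned}\right.
\end{equation}
We write $\overline\bu$ for the average in $x$, and $\bu_{\neq}=\bu-\overline\bu$.

\begin{theorem}\label{thm1}
For every sufficiently small $\nu$, the system \eqref{NS} with $f=0$ has a smooth travelling wave $\bu(x-ct,y,z)$ with $|c-1|\lesssim\nu^{1/2}$ and
\begin{gather*}
\|\bu\|_{H^2}\sim\|\overline\bu_1\|_{L^2}\sim\nu^{1/2},\qquad \|(\overline\bu_2,\overline\bu_3)\|_{L^2}\sim\nu^{3/2},\\
\|\bu_{\neq}\|_{L^2}\sim\nu^{5/4},\qquad \|y\,\bu_{\neq}\|_{L^2}\lesssim\nu^{3/2}.
\end{gather*}
\end{theorem}

\begin{theorem}\label{thm2}
For every integer $N\ge2$ there are $C,\nu_0>0$ with the following property. For $0<\nu\le\nu_0$ there are a smooth divergence-free $\bu_0$ vanishing on the walls, a smooth force $f$, and a time $t_*\le C\nu^{-1}|\log\nu|$, such that
\[
\|\bu_0\|_{H^N}\le C\nu^{3/2},\qquad \sup_{t\ge0}\|f(t)\|_{H^N}\le\nu^N,\qquad f=0\ \text{ for }t\ge t_* .
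\]
The strong solution of \eqref{NS} is global, and for $t\ge t_*$ it equals a travelling wave as in Theorem \ref{thm1}. In particular it never returns to Poiseuille flow.
\end{theorem}

We make some remarks on these results.

\begin{itemize}
\item[1.] By Theorem \ref{thm1}, the basin of attraction of plane Poiseuille flow has radius $O(\nu^{1/2})$ in $H^2$. The waves realize the vortex--wave interaction of Hall and Smith \cite{HS,HSh}, or the self-sustaining process of Waleffe \cite{Wa}, with wavelengths independent of $\nu$. We know of no earlier rigorous construction of this kind for the channel. The proof uses no numerical computation.

\item[2.] By Theorem \ref{thm2}, a relaminarization theorem that tolerates a force of size $\nu^N$, for some $N$, cannot hold in any Sobolev space with an exponent below $\frac32$. This is the instability half of Chapman's prediction, with transition meaning failure to decay. The initial data are smaller than the final state by a factor $\nu$.

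\item[3.] We do not remove the force from Theorem \ref{thm2}. For the strictly unforced problem, our only upper bound on the basin is that of Theorem \ref{thm1}. Nor do we prove decay below $c\nu^{3/2}$.

\item[4.] The same proofs apply to any fixed periods in $x$ and $z$.
\end{itemize}

\subsection{Ideas and sketch of the proof}

\subsubsection{Reformulation of the nonlinear system}
Fix a large even integer $H$, and put
\[
k=1/H,\qquad \ep=\delta^2=(\nu H^3)^{1/2}.
\]
We take $H(x-t,y,z)$, $t/H$ and $H^2\bu$ as new variables and keep the old names. The channel becomes $|y|\le H$, the laminar flow $-y^2e_1$, and the viscosity $\ep^2$. With $T=\ep^2t$ and $Y=y/\delta$, we look for
\begin{equation}\label{ansatz}
\bu=(\ep S,\ep^3V)(T,y,z)+\delta^{13/4}\sum_{n\ne0}b^{|n|/2}\psi_n(T,Y,z)e^{ink(x-x_0(T))},\qquad b=\delta^{5/2}\mu(T).
\end{equation}
Here $S$ is the streak, $V=(V_2,V_3)$ are the rolls, and $\mu\ge0$ is the energy of the wave. We write $\psi_n=(u_n,\delta v_n,w_n)=\overline{\psi_{-n}}$. All velocities are divergence free and vanish on the walls. They are invariant under the reflections in $y$ and in $z$; in particular $v_n$ is odd in $Y$. The fields $S,V$ are $2\pi$-periodic in $z$, and $\psi_n(z+2\pi)=(-1)^n\psi_n(z)$.

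On the mode $n\ge1$ put $\al=nk$, $\nabla_\delta=(i\al\delta,\pa_Y,\delta\pa_z)$ and $\Delta_\delta=\nabla_\delta\cdot\nabla_\delta$. For a function $s(y,z)$ let $U=s(\delta Y,z)-Y^2$ and
\[
\cL_s\psi=(i\al U-\Delta_\delta)\psi+(U_Yv+U_zw)e_1+\delta^{-1}\nabla_\delta p ,
\]
where the pressure enforces $i\al u+v_Y+w_z=0$. With $\mathsf c=\ep x_0'$ and $2\sigma=\ep\mu'/\mu$, the unforced equations are
\begin{equation}\label{wave}
\ep\pa_T\psi_n+n\sigma\psi_n+\cL_{S-\mathsf c}\,\psi_n+\cN_n(\psi,V,b)=0,\qquad n\ge1,
\end{equation}
\begin{equation}\label{mean}
\left\{\begin{aligned}
&(\pa_T-\Delta)V+\nabla\overline p=-\dv(\mu\tau_\perp+\ep V\otimes V),\\
&(\pa_T-\Delta)S-2yV_2=-\ep V\cdot\nabla S-\ep^2\mu(\dv\tau)_1 .
\end{aligned}\right.
\end{equation}
The Reynolds stress is $\tau=\delta^{-1}\sum_{n\neq0} b^{|n|-1}\psi_n\otimes\psi_{-n}$, and $\tau_\perp$ is its $(y,z)$ block. The nonlinear term is
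\begin{align*}
\cN_n={}&\delta^{5/4}\sum_{j+l=n}b^{(|j|+|l|-n)/2}\big(ilk\,u_j+v_j\pa_Y+w_j\pa_z\big)\psi_l\\
&+\ep^2\big(\delta^{-1}V_2\pa_Y+V_3\pa_z\big)\psi_n+\ep^2\big(\delta v_n\pa_y+w_n\pa_z\big)(0,V).
\end{align*}

\subsubsection{The self-sustaining loop}
As $\delta\to0$ the wave concentrates on the centre plane. (For computed waves that concentrate on the axis of a pipe, see \cite{OTHO}.) In Section \ref{s2} we reduce its equation to a Rayleigh-type equation in $z$, with a coefficient given by Gamma functions. In Section \ref{s3} we find a neutral mode of this equation for small $k$. Its speed is close to the maximum of the streak. A weak inviscid damping is balanced by a destabilizing effect of viscosity, which recalls the viscous centre modes of swirling flows \cite{SNB}.

If the streak on the centre plane has shape $-F$, with $\min F=0$, then the stress of this mode is nearly proportional to $F^{3/2}$. This stress drives rolls, which lift up a streak of shape $-|\pa_z|^{-3}F^{3/2}$. The resulting map of $F$ preserves a cone. Sections \ref{s4} and \ref{s5} give uniform estimates for the non-zero and zero modes, and Section \ref{s6} closes the loop by Schauder's theorem.

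\subsubsection{Reaching the travelling wave}
The energy obeys $\ep\mu'=2\sigma\mu$, so the streak must stay almost neutral while the wave is present. This constraint is familiar from formal slow--fast theories \cite{MC}. The growth rate $\sigma$ responds to $\mu$ through an integral of order $\frac52$. The resulting equation is stiff and unstable, and $\mu$ must rise from nearly zero, which is far outside the linear regime. In Section \ref{s7} we solve it by a degree argument in a negative norm, which allows $\mu$ to have short bursts. The solution has a fictitious past. In Section \ref{s8} we reproduce the effect of this past by initial rolls, and correct the solution to high order. The remainder is the force.

\smallskip
\noindent\textbf{Notation.} We write $\|\cdot\|$ for the $L^2$ norm and $\jp a=(1+|a|^2)^{1/2}$. The relation $a\sim b$ means $a\lesssim b\lesssim a$. Constants never depend on $\delta$. In Section \ref{s3} they do not depend on $k$; afterwards they may. For $g=\sum g_n(y)e^{inz}$ let $\|g\|_{L^pH^m}^2=\sum\jp n^{2m}\|g_n\|_{L^p_y}^2$, and put
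\[
\|S\|_{\cS^m}=\|S\|_{L^\infty H^{m+1}}+\|S_y\|_{L^\infty H^m}.
\]
With $\Lambda=(\al^2-\pa_z^2)^{1/2}$, the norms on one non-zero mode are
\[
|\cF|_m=\|\Lambda^m(\al\cF^1,\Lambda\cF^2,\Lambda\cF^3)\|_{L^2(dYdz)},\qquad
\|\psi\|_m=|\jp Y\psi|_m+|\nabla_\delta\psi|_m .
\]
For sequences of modes these norms are summed over $n\ge1$. By incompressibility and Hardy's inequality, $\|\psi\|_m$ also controls $\|\Lambda^mv\|$. Finally, $\chi$ is an even cutoff, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$.

\section{The centre layer}\label{s2}

For $\Im W>-2^{-1/2}$ the complex oscillator $L_W=-\pa_Y^2-i(W+Y^2)$ is invertible on $L^2(\R)$. Let $g=g_W\in L^2$ solve $L_Wg=1$. Its Fourier transform is even. For $\xi>0$ it is the decaying solution of
\[
\hat g''=Q\hat g,\qquad Q=W+i\xi^2,\qquad \hat g'(0+)=-i\pi .
\]
Thus $\hat g$ is a multiple of the parabolic cylinder function $U(\widetilde W/2,\sqrt2e^{i\pi/8}\xi)$, where $\widetilde W=e^{-i\pi/4}W$. The classical values of $U$ and $U'$ at zero give
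\[
\varrho:=\Big(\frac{\hat g(0)}{\hat g'(0+)}\Big)^2=\frac{e^{-i\pi/4}\,\Gamma\big(\frac{\widetilde W+1}4\big)^2}{4\,\Gamma\big(\frac{\widetilde W+3}4\big)^2}.
\]
Define $h(W)=(1+iW^2)\varrho-iW$, and $G(W)=\|g_W\|^2$ for real $W$.

\begin{lemma}\label{lemIG}
(1) There is an analytic function $I$ without zeros such that $I'=-hI$. As $W\to\infty$ in $\Im W\ge0$, it has a complete, differentiable expansion
\begin{equation}\label{Iexp}
I(W)=W^{-3/2}\Big(1-\frac{15i}{16W^2}+O(W^{-4})\Big).
\end{equation}
(2) We have $W^{3/2}G\to\frac\pi2$ as $W\to+\infty$, and $|W|^{5/6}G\to g_0>0$ as $W\to-\infty$. These asymptotic relations may be differentiated, and $|G^{(j)}|\lesssim\jp W^{-j}G$.
\end{lemma}

\begin{proof}
Stirling's series gives $\varrho=W^{-1}(1-\frac i2W^{-2}-\frac{11}8W^{-4}+\cdots)$. Hence $h=\frac32W^{-1}-\frac{15i}8W^{-3}+\cdots$, which proves (1).

For (2), put $\xi=|W|^{1/2}t$. The equation becomes $\hat g_{tt}=W^2q\hat g$ with $q=\pm1+it^2$. On $t\ge0$ we have $q\ne0$ and $\Re\sqrt q\ge0$. So the Liouville--Green expansion holds uniformly, to every order in $|W|^{-1}$ \cite[Ch.~10]{Ol}:
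\[
|\hat g|^2=\pi^2|W|^{-1}|q|^{-1/2}\exp\Big(-2|W|\Re\int_0^t\sqrt q\Big)(1+\cdots).
\]
Near $t=0$, the real part of the integral is about $t$ for the upper sign and $t^3/6$ for the lower one. Laplace's method gives a complete expansion of $G=\pi^{-1}\int_0^\infty|\hat g|^2d\xi$ in powers of $|W|$, with the stated leading terms.

Next, the real and imaginary parts of $\jp{L_Wu,u}$, with $\|u\|^2\le2\|Yu\|\|u_Y\|$, bound $\|L_W^{-1}\|$ polynomially. Since $\pa_Wg=iL_W^{-1}g$, each derivative of $G$ is polynomially bounded. By interpolation, the complete expansion can be differentiated term by term.
\end{proof}

The formal limit of $\cL_s\psi=\cF$ is the \emph{layer problem} for $Y\in\R$, in which $s$ and $p$ depend only on $z$:
\begin{equation}\label{layer}
\left\{\begin{aligned}
&\big(i\al(s-Y^2)-\pa_Y^2\big)(u,w)+(-2Yv+s'w+i\al p,\ p')=(\cF^1,\cF^3),\\
&i\al u+v_Y+w_z=0 .
\end{aligned}\right.
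\end{equation}
We consider solutions with $u,w$ even in $Y$, $v$ odd, and $\jp Y(u,w,w_z),v\in L^2$.

\begin{lemma}\label{lemred}
Let $W=-\al^{1/2}s$, with $\Im W>-\frac12$, and $P=\al^{-1/2}p$. A solution of \eqref{layer} satisfies
\begin{equation}\label{ODEf}
P''-\al^2P-h(W)W'P'=\mathcal M,
\end{equation}
where $\mathcal M$ is linear in $\cF$ and $\|\mathcal M\|\lesssim|\cF|_0$. If $\cF^3=0$, then $w=-P'g_W(\al^{1/4}Y)$. If moreover $i\al^{1/2}\cF^1=\theta(z)e^{-Y^2/L^2}$, then $\mathcal M=\theta\,\mathsf m_L(W)$, where $\mathsf m_L$ is analytic and tends to $1$ locally uniformly as $L\to\infty$. If $\cF=0$ and $P=0$, the solution vanishes.
\end{lemma}

\begin{proof}
Rescale $Y,v$ by $\al^{1/4}$ and $\cF$ by $\al^{-1/2}$. Then $w=-P'g+L_W^{-1}\cF^3$. Eliminating $u$ gives
\[
L_Wv_Y+2iYv=P''-\al^2P+2iW'P'g-q,\qquad q=i\al\cF^1+\pa_z\cF^3+2iW'L_W^{-1}\cF^3 .
\]
Let $Z=i\xi\hat v$ and $X=Z'+2Z/\xi$. The function $X$ is odd, and the Fourier transform of the equation reads
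\[
X'-QZ=2W'P'\hat g+i\hat q\quad(\xi>0),\qquad X(0+)=-i\pi(P''-\al^2P).
\]
The function $\phi=\hat g'-W\xi\hat g$ solves $\phi''-2\phi'/\xi=Q\phi$, with $\phi(0)=-i\pi$ and $\phi'(0)=0$. Hence $(X\phi-Z\phi')'=(X'-QZ)\phi$, and
\[
\pi^2(P''-\al^2P)=2W'P'\int_0^\infty\hat g\phi+i\int_0^\infty\hat q\phi .
\]
From $(\hat g'^2-Q\hat g^2)'=-2i\xi\hat g^2$ we get $2\int_0^\infty\hat g\phi=\pi^2h$. This is \eqref{ODEf}. For the Gaussian force, $\hat q\to2\pi\theta\boldsymbol\delta_0$, which gives $\mathsf m_L\to1$. If $\cF=0$ and $P=0$, then $X=\int_0^\xi QZ$ and $Z=\xi^{-2}\int_0^\xi\xi^2X$, so $Z=0$.
\end{proof}

\section{The reduced Rayleigh equation}\label{s3}

For $\cF=0$, equation \eqref{ODEf} reads
\begin{equation}\label{ODE}
\big(I(W)P'\big)'=\al^2I(W)P .
\end{equation}
In our symmetry class $P$ is even, with $P(\pi)=0$ for odd $n$ and $P'(\pi)=0$ for even $n$. Throughout this section $k$ is small.

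\subsection{A cone of profiles}
For an even $2\pi$-periodic $R$, let $\mathcal TR$ be the function of the form $c_1|\pa_z|^{-3}R+c_2$ with $\mathcal TR(0)=0$ and $(\mathcal TR)''(0)=2$. Let $\mathcal C$ be the convex set of even $F\in H^5(\T)$ with $F(0)=0$, $F''(0)=2$ and
\begin{equation}\label{cone}
\begin{gathered}
F'\ge c_0F(\pi)\sin z\ \text{ on }[0,\pi],\qquad -F''''(0)\ge c_0F(\pi),\\
\|F\|_{H^2}\le C_0F(\pi),\qquad \|F\|_{H^5}\le C_1F(\pi).
\end{gathered}
\end{equation}

\begin{lemma}\label{lemcone}
The constants can be chosen so that $\mathcal C$ is nonempty and, for $F\in\mathcal C$, the function $\mathcal T(F^{3/2})$ satisfies \eqref{cone} with $2c_0$, $C_0/2$, $C_1/2$.
\end{lemma}

\begin{proof}
Let $R$ be increasing on $[0,\pi]$, and $\mathfrak m=\int_0^\pi R'\sin z$. Let $E$ be $|\pa_z|^{-3}R$ minus its value at $0$. On odd functions, $|\pa_z|^{-1}$ has the kernel
\[
\frac1{2\pi}\log\Big(1+\frac{\sin z\sin z'}{\sin^2((z-z')/2)}\Big)\gtrsim\sin z\sin z',\qquad z,z'\in(0,\pi).
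\]
Thus $-E'''\gtrsim\mathfrak m\sin z$ and $E'\gtrsim\mathfrak m\sin z$. Since $|\sin nz|\le n\sin z$, the non-constant Fourier coefficients of $R$ are $O(\mathfrak m)$. So $\|E\|_{H^2}\sim E(\pi)\sim\mathfrak m$, with absolute constants. This fixes $c_0$ and $C_0$.

For $R=F^{3/2}$, the first and third conditions in \eqref{cone} give $F\gtrsim F(\pi)z^2$ and $|F'|\lesssim F(\pi)z^{1/2}$. Hence $\|R\|_{H^2}\lesssim F(\pi)^{3/2}\lesssim\mathfrak m$, which fixes $C_1$. At each step we may weaken the constants so that $2-2\cos z\in\mathcal C$.
\end{proof}

For $F\in\mathcal C$ we have $F=z^2-\kappa z^4+O(|z|^{9/2})$ with $\kappa\sim1$, and $M=\int_0^\pi F^{3/2}\sim1$. For parameters $p_1\in[\frac12,2]$ and $p_2\in[1-k^{1/2},1+k^{1/2}]$, put
\begin{equation}\label{param}
d=\frac{k^2M}{p_2},\qquad \la^{-2}=\frac{3\pi}2p_1\kappa d,\qquad A=\frac\la d,\qquad r=\frac Fd,\qquad W=AF-\la=\la(r-1).
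\end{equation}
Thus $d\sim k^2$ and $\la\sim k^{-1}$. We take $s=-k^{-1/2}W$. The mode $n$ then obeys \eqref{ODE} with $\al=nk$ and with $\sqrt n(A,\la)$ in place of $(A,\la)$.

\subsection{The fundamental mode}
Let $P$ be the even solution of \eqref{ODE} with $P(0)=1$. Put
\[
J=A^{3/2}I(W),\qquad \Phi_0=d\int_0^zJ,\qquad \Phi=d\int_0^zJP,\qquad \varpi=1+(|r-1|+\la^{-1})^{-1/2},
\]
so that $P'=\al^2d^{-1}\Phi/J$. For $r\ge4$, \eqref{Iexp} gives
\begin{equation}\label{Jout}
J=(F-d)^{-3/2}\big(1+O(\la^{-2}r^{-2})\big).
\end{equation}

\begin{lemma}\label{lemP}
For every $n\ge1$ we have $|\Phi_0|\lesssim\varpi$, and $\Phi_0=-1+O(k+r^{-1})$ for $r\ge4$. Where $\al^2(z^2+d)$ is small,
\begin{equation}\label{Volt}
|\Phi-\Phi_0|\lesssim\al^2(z^2+d)\varpi .
\end{equation}
For $n=1$,
\begin{equation}\label{disp}
\Re P(\pi)=1-p_2+O(k),\qquad \Im P(\pi)=\tfrac{3\pi}4\kappa d\,(p_1-1)+O(k^{5/2}).
\end{equation}
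\end{lemma}

\begin{proof}
For $z\le1$ we use $r$ as variable. Then $dz=\frac12d^{1/2}r^{-1/2}\mathsf j\,\mathrm dr$, where
\[
\mathsf j=1+\tfrac32\kappa d\,r+\mathsf j_1,\qquad |(r\pa_r)^l\mathsf j_1|\lesssim(d\,r)^{5/4}\quad(l\le3).
\]
Thus $\Phi_0=\frac12\int_0^rI_\la r^{-1/2}\mathsf j\,\mathrm dr$, with $I_\la=\la^{3/2}I(\la(r-1))$. By \eqref{Iexp}, the function $I_1(W)=\int_W^\infty I$ is $O(\jp W^{-1/2})$ on the whole real line. One integration by parts near $r=1$ gives $|\Phi_0|\lesssim\varpi$.

In the same way, $\mathsf j_1$ contributes $O(d^{5/4})$ to the integral over $r\le4$. By \eqref{Jout}, its remaining contribution and that of $z\ge1$ are $O(k)$, with imaginary part $O(k^4)$. In the other two terms we move the path above $r=1$ and insert \eqref{Iexp}. On this path, for $X>1$,
\begin{gather*}
\int_0^X\frac{\mathrm dr}{(r-1)^{3/2}r^{1/2}}=-2\sqrt{\frac X{X-1}},\qquad
\Im\int_0^X\frac{r^{1/2}\,\mathrm dr}{(r-1)^{3/2}}=-\pi,\\
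\int_0^\infty\frac{\mathrm dr}{(r-1)^{7/2}r^{1/2}}=-\frac{16}{15}.
\end{gather*}
Hence
\[
\Phi_0(\pi)=-1+O(k),\qquad \Im\Phi_0(\pi)=\frac1{2\la^2}-\frac{3\pi}4\kappa d+O(k^{5/2}).
\]
The first term of the imaginary part is viscous, and the second is inviscid. With \eqref{Jout}, this proves the claims on $\Phi_0$.

Next, $\Phi$ solves
\[
\Phi(z)=\Phi_0(z)+\al^2\int_0^z\frac{\Phi_0(z)-\Phi_0(z')}{d\,J(z')}\,\Phi(z')\,dz' .
\]
For $r(z')\le4$ we have $|J(z')|^{-1}\lesssim d^{3/2}\varpi(z')^{-3}$, and beyond that we have \eqref{Jout}. So the kernel times $\varpi(z')$ is $O((z'+d^{1/2})\varpi(z))$. This gives \eqref{Volt}.

Let $n=1$ and $r(z)\ge4$. The region $r(z')\le4$ contributes $O(k^4)$. Elsewhere the kernel is real up to a relative error $O(k^2)$. Therefore $\Im\Phi(z)=\Im\Phi_0(\pi)+O(k^4+k^2r^{-3})$. We insert this in $P(\pi)=1+p_2M^{-1}\int_0^\pi\Phi/J$, where $r\le4$ again contributes $O(k^4)$, and obtain \eqref{disp}.
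\end{proof}

\begin{lemma}\label{lemR}
For $n=1$, the stress $R=\frac2\pi M^2A^{3/2}G(W)|P'|^2$ satisfies
\begin{equation}\label{R2}
|R''|\lesssim k^{-1/2}\jp r^2G(W).
\end{equation}
Moreover $\|R-F^{3/2}\|_{H^2(0,\pi)}\to0$ as $k\to0$, uniformly in $F,p_1,p_2$.
\end{lemma}

\begin{proof}
For $r\le4$ we have $|W'|\lesssim k^{-2}$ and $|W''|\lesssim k^{-3}$, and Lemma \ref{lemP} gives $|P'|\lesssim k^4\jp W$. The equation $P''=k^2P+hW'P'$ then gives $|P''|\lesssim k^2$ and $|P'''|\lesssim\jp W^{-1}$. For $r\ge4$ we get $|P^{(j)}|\lesssim z^{4-j}$ for $j=1,2,3$ in the same way. Now \eqref{R2} follows from Lemma \ref{lemIG}(2).

Since $G\to0$ at both infinities, $\int_{r\le4}G^2dz=o(k)$. Thus $R''\to0$ in $L^2(r\le4)$. For $r\ge4$ we have $|R''|\lesssim z$. Away from $z=0$, the differences $P'+F^{3/2}/M$ and $\frac2\pi A^{3/2}G-F^{-3/2}$ tend to zero in $C^2$.
\end{proof}

\subsection{The higher harmonics}

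\begin{lemma}\label{lemres}
For small $k$ and every $n\ge2$ we have $P(\pi)P'(\pi)\ne0$.
\end{lemma}

\begin{proof}
Suppose that this fails along a sequence with $k\to0$. We pass to subsequences freely.

\textbf{Case 1.} $\al k\to0$. Let $z_1=\min(\pi,c/\al)$, with $c$ small and fixed. By Lemma \ref{lemP},
\[
\Phi(z_1)=-1+O(c^2)+o(1),\qquad P(z_1)=1-\big(1+O(c^2)+o(1)\big)\frac{n^2}M\int_0^{z_1}F^{3/2}.
\]
The number $n^2M^{-1}\int_0^{z_1}F^{3/2}$ is at least $4$ if $z_1=\pi$, and tends to infinity otherwise. So $\Re(\Phi\overline P)>0$ at $z_1$. For $z\ge z_1$ we have $\Re J>0$, so $\Re(\Phi\overline P)$ increases. This is a contradiction.

\textbf{Case 2.} $\al k\gtrsim1$. Now $|P|$ is periodic, and we normalize $\max|P|=1$. With $B=h(W)W'$,
\begin{equation}\label{convex}
\tfrac12(|P|^2)''=|P'|^2+\al^2|P|^2+\Re(BP'\overline P).
\end{equation}
Let $z_c\sim k$ be the zero of $W$ in $(0,\pi)$. Since $|B|\lesssim|z-z_c|^{-1}$ there, the maximum lies within $O(1/\al)$ of $z_c$. Put $t=\al(z-z_c)$ and $\Gamma=W'(z_c)/\al$. Then $\mathsf w=W/\Gamma$ tends to $t+\gamma t^2$ in $C^2_{loc}$, where $\gamma=\lim(2\al z_c)^{-1}\ge0$.

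If $\Gamma$ stays bounded, then $\gamma=0$, and the limit of $P$ solves $P_{tt}-P=\Gamma h(\Gamma t)P_t$. If $\Gamma\to\infty$, put $\mathsf I=\Gamma^{3/2}I(W)$, $\mathsf I_1=\Gamma^{1/2}I_1(W)$ and $X=\mathsf IP_t+\mathsf I_1P/\mathsf w_t$. Near $t=0$,
\[
P_t=(X-\mathsf I_1P/\mathsf w_t)/\mathsf I,\qquad X_t=\mathsf I_1(P/\mathsf w_t)_t .
\]
The coefficients of this system converge in $L^1$. The limit system is regular and analytic in the variable $t^{1/2}$, with $0\le\arg t\le\pi$. So the limit of $P$ solves $P_{tt}-P=\frac32(\mathsf w_t/\mathsf w)P_t$, and its two sides are joined by continuation through $\Im t>0$. In both situations the limit is nonzero, and bounded on the real axis.

If $\gamma=0$, the limit is also bounded on every line $\Im t=\text{const}>0$. On a high enough line, \eqref{convex} gives $(|P|^2)_{tt}\ge|P|^2$, so $P=0$. If $\gamma>0$, the limit is recessive at $+\infty$. Thus $P=c\,t^{3/2}e^{-t}(1+o(1))$ with $c\ne0$, and this also holds on the vertical ray from $t=-1/(2\gamma)$. On that ray the equation is real, and $P_t$ vanishes at its foot. So $P$ is a multiple of a real function there, which contradicts the asymptotics.
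\end{proof}

\subsection{The feedback coefficient}
The next lemma is needed only for Theorem \ref{thm2}. We cannot evaluate the leading terms of the quantity in question. Instead we find an explicit term whose exponent is not an integer.

\begin{lemma}\label{lemfeed}
Let $n=1$, $P(\pi)=0$ and $\mathfrak p=P^2+k^{-2}P'^2$. For small $k$,
\[
\int_0^\pi I'(W)\mathfrak p\,dz\ne0,\qquad \Im\frac{\int_0^\pi I'(W)\mathfrak p\,R''\,dz}{\int_0^\pi I'(W)\mathfrak p\,dz}\ne0 .
\]
\end{lemma}

\begin{proof}
By \eqref{disp}, $\frac32\kappa d=(\pi\la^2)^{-1}+O(k^{5/2})$. By the proof of Lemma \ref{lemP}, $\mathfrak p=1+O(k^4\jp r^3)$, and $\Im\mathfrak p=O(k^4+k^6r^3)$ for $r\ge4$.

\textbf{Step 1.} \emph{The denominator.} Let $\mathcal D=\la^{5/2}d^{-1/2}\int_0^\pi I'(W)\mathfrak p\,dz$. The term $\mathfrak p-1$ contributes $O(k^4\la^{3/2})$ from $r\le4$. From $r\ge4$ it contributes $O(k^2)$, with imaginary part $O(k^4)$. The rest is computed like $\Phi_0(\pi)$, with two integrations by parts for $\mathsf j_1$. This gives, with an absolute constant $c_1$,
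\begin{equation}\label{den}
\Re\mathcal D=-1+O(k^2),\qquad \Im\mathcal D=c_1\la^{-2}+O(k^{5/2}).
\end{equation}

\textbf{Step 2.} \emph{The numerator.} The function $\Upsilon=\Phi/(\la^{1/2}I(W))$ is a positive multiple of $P'$. Put $\mathcal B=-\la^{-1}d^{1/2}\int_0^\pi I'(W)\mathfrak p\,(G|\Upsilon|^2)''dz$. By \eqref{R2}, the region $r\ge4$ contributes $O(k^3)$, and on $r\le4$ we may replace $\mathfrak p$ by $1$. An integration by parts gives
\begin{gather*}
\mathcal B=\int_{-\la}^{3\la}\mathcal J\,dW+O(k^3),\qquad \mathcal J=\frac{2r^{1/2}}{\mathsf j}\,I''\,\pa_W(G|\Upsilon|^2),\\
2I\Upsilon=\int_{-\la}^WI\,r^{-1/2}\mathsf jP\,dW .
\end{gather*}
Replace $\mathsf j$ and $\mathsf jP$ by $1+r/(\pi\la^2)$. This changes $\Upsilon$ by $O(k^{5/2}r^{1/2}\jp W)$, $\pa_W\Upsilon$ by $O(k^{5/2}r^{-1/2})$, and $\mathcal B$ by $O(k^{5/2})$. Now everything depends only on $\la$. With $r=1+W/\la$, write
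\[
r^{-1/2}\Big(1+\frac r{\pi\la^2}\Big)=\sum_{j=0}^2\la^{-j}q_j(W)+q_*,\qquad |q_*|\lesssim r^{-1/2}\la^{-3}\jp W^3,
\]
where $q_j$ is a polynomial of degree $j$. Let $2I\Upsilon_j$ be the primitive of $Iq_j$ whose expansion at infinity has only half-integer powers. Then $\Upsilon_j=O(\jp W^{j+1})$, and
\[
2I\Big(\Upsilon-\sum_{j\le2}\la^{-j}\Upsilon_j\Big)=c_\la+\int_0^WIq_*\,dW .
\]
Evaluate this at $W=-\la$ and use \eqref{Iexp}. Up to $O(\la^{-5/2})$, the constant $c_\la$ is a multiple of the finite part of $\int_0^1t^{-3/2}(1-t)^{-1/2}dt$. This finite part is the Beta value $\mathrm B(-\frac12,\frac12)=0$. Consequently $\mathcal J=\sum_{j\le2}\la^{-j}\mathcal J_j(W)+\mathcal J_*$, with
\[
|\mathcal J_j|\lesssim G\jp W^{j-5/2},\qquad |\mathcal J_*|\lesssim G\big(\la^{-3}\jp W^{1/2}+\la^{-5/2}\jp W^{-2}\big).
\]
Therefore
\[
\mathcal B=\sum_{j\le2}\la^{-j}\int_\R\mathcal J_j+\Big[\int_{-\la}^0\mathcal J_*-\sum_{j\le2}\la^{-j}\int_{-\infty}^{-\la}\mathcal J_j\Big]+O(k^{5/2}).
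\]

Put $W=-\la t$ with $0<t<1$. Then $\Upsilon/\la\to t\sqrt{1-t}$. By Lemma \ref{lemIG},
\[
\la^{10/3}\mathcal J\to ic_2\,t^{-10/3}(7-13t)\sqrt{1-t},\qquad c_2\in\R\setminus\{0\}.
\]
The functions $\la^{10/3-j}\mathcal J_j$ converge to the first three terms of the expansion of this limit at $t=0$. By dominated convergence, $\la^{7/3}$ times the bracket tends to the finite part
\[
ic_2\big(7\mathrm B(-\tfrac73,\tfrac32)-13\mathrm B(-\tfrac43,\tfrac32)\big)=-\tfrac{147}5\,ic_2\,\mathrm B(-\tfrac73,\tfrac32)\ne0 .
\]

With \eqref{den}, we conclude that $\Im\mathcal B-\Re\mathcal B\,\Im\mathcal D/\Re\mathcal D$ is a fixed polynomial in $\la^{-1}$ of degree at most two, plus $(c_3+o(1))\la^{-7/3}$ with $c_3\ne0$. Whatever the polynomial is, this is nonzero for large $\la$.
\end{proof}

\section{Resolvent estimates for non-zero modes}\label{s4}

We add one unknown $\varsigma\in\mathbb C$ and one constraint to the fundamental mode, and consider
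\begin{equation}\label{bord}
\cL_s\psi_1+\varsigma\Theta=\cF_1,\qquad \ell(\psi_1):=\iint w_1\overline{w_0}=\ell_0,\qquad \cL_s\psi_n=\cF_n\quad(n\ge2).
\end{equation}

\begin{proposition}\label{propres}
Let $m\ge4$, and let $\delta\to0$ along a sequence. Assume that $s$ is real and bounded in $\cS^m$, and that $s(0,\cdot)$ converges. Assume that $\Theta$ is bounded in $|\cdot|_m$ and converges weakly, and that $w_0$ converges in $L^2$. Suppose that the limiting layer version of \eqref{bord} has only the trivial solution for zero data. Then, for small $\delta$, \eqref{bord} is uniquely solvable and
\[
\|\psi\|_m+|\varsigma|\lesssim|\cF|_m+|\ell_0| .
\]
If the data are bounded and converge weakly, then the solution converges weakly to that of the layer problem, and $\Lambda^mw_1$ converges in $L^2$.
\end{proposition}

\begin{proof}
We first prove, for $\cL_s\psi=\cF$ on one mode and with no parity in $z$ assumed, that
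\begin{equation}\label{fred}
\|\psi\|_0\lesssim|\cF|_0+\mathbf 1_{\al\le\al_0}|\psi|_{-1}
\end{equation}
for some $\al_0$ and all small $\delta$. In this proof $\nabla$, $\dv$ and $\Delta$ are the operators built from $\nabla_\delta$. Put
\[
L=i\al U-\Delta,\quad \om=\Delta v,\quad \eta=\al\Lambda^{-1}(u_z-i\al w),\quad \mathcal R=-i\Lambda^{-1}\pa_z,\quad E=|\cF|_0+|\psi|_0 .
\]
The functions $\al u$ and $\Lambda w$ are obtained from $v_Y$ and $\eta$ by bounded multipliers. So $|\psi|_0\sim\|\nabla v\|+\|\eta\|$. We have $|\nabla s|\lesssim\delta$ and $\al\delta\|v\|\le\|\nabla v\|$, and the commutators $[\Lambda,s]$ and $\al[\mathcal R,s]$ are bounded. Eliminating the pressure gives
\begin{gather}
i\al\big(\dv(U\nabla v)+2(Yv)_Y\big)-\Delta^2v=\dv g_1,\qquad L\om+2i\al v=\dv g_2,\label{OS}\\
L\eta=2i\al Y\mathcal Rv+g_3+\al\Lambda^{-1}g_4 .\label{Sq}
\end{gather}
The two equations in \eqref{OS} are two forms of the same one. The sources satisfy
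\[
\|(g_1,g_2,g_3)\|\lesssim|\cF|_0+\al\|w\|+\al\delta\|v\|,\qquad \|(g_1,g_2,g_3,g_4)\|\lesssim E,
\]
except that $g_2$ also contains a term that produces $-i\al\nabla s\cdot\nabla v$. That term is $O(E)$ when written as a divergence, and $\al\nabla s\cdot\nabla v$ is $O(\al\delta E)$ in $L^2$.

\textbf{Step 1.} \emph{The bound $\|\psi\|_0\lesssim E$.} Test the first form of \eqref{OS} with $v$. The imaginary part gives
\begin{equation}\label{out}
\|Y\nabla v\|^2+\|v\|^2\lesssim\|\nabla v\|^2+\al^{-1}E\|\nabla v\|\lesssim E^2 .
\end{equation}
Next test it with $(1-\chi(2\delta Y))^4v$, and take the real part. The terms with a factor $\al$ are bounded by $\al\|Yv_Y\|\|v\|_{L^2(|\delta Y|\ge1/2)}\lesssim\|Y\nabla v\|^2$. Hence $\|\om\|_{L^2(|\delta Y|\ge1)}\lesssim E$, up to the walls.

Now let $\chi_\delta=\chi(\delta Y)$, and test the second form with $\chi_\delta^2\om$. The real part gives
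\begin{equation}\label{ens}
\|\nabla(\chi_\delta\om)\|^2\lesssim|\jp{\dv g_2,\chi_\delta^2\om}|+\delta^2E^2+\al\delta\|v\|\|v_Y\| .
\end{equation}
So $\|\nabla(\chi_\delta\om)\|\lesssim E$. Since $\|\chi_\delta\om\|^2\le\|\nabla v\|\|\nabla(\chi_\delta^2\om)\|$, also $\|\om\|\lesssim E$.

Let $\chi_R=\chi(Y/R)$, with $R$ so large that $-U\ge Y^2/2$ for $|Y|\ge R$. The large term in \eqref{Sq} cancels in the equation for
\[
\eta^\sharp=\eta+Y\chi_R\mathcal R\om-2Y(1-\chi_R)U^{-1}\mathcal Rv .
\]
Indeed $L\eta^\sharp=g_5+\dv g_6$ with $\|(g_5,g_6)\|\lesssim E$, and $\eta^\sharp$ vanishes on the walls. Testing with $\eta^\sharp$ gives $\|\nabla\eta^\sharp\|+\|Y\eta^\sharp\|\lesssim E$. This completes Step 1.

To prove \eqref{fred} we argue by contradiction, with $\delta\to0$, $\|\psi\|_0=1$ and $|\cF|_0\to0$. By Step 1 it is enough to show that $|\psi|_0\to0$ in each of the next two cases.

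\textbf{Step 2.} \emph{The case $\al\to\infty$.} The function $\mathcal Z=U\om+2v$ is locally bounded in $H^1$. By \eqref{OS} it is locally $O(\al^{-1})$ in $H^{-1}$. So $\mathcal Z\to0$ in $L^2_{loc}$. We use a localized form of the identity of \cite{CEW}. For $B=Y\chi_R$,
\[
\Re\jp{\mathcal Z,2B\om_Y+B'\om}=-\int BU_Y|\om|^2+4\int B'|v_Y|^2-\int B'''|v|^2 .
\]
We have $-BU_Y\ge-CR\delta$. With \eqref{out}, this gives $\|v_Y\|^2\lesssim R^{-2}+o(1)$ for every $R$. Since $v$ is odd, $v\to0$ in $L^2_{loc}$. By interpolation and \eqref{out}, $\|\nabla v\|+\|v\|\to0$, and $\om\to0$ in $L^2_{loc}$.

Similarly $U\eta^\sharp\to0$ in $L^2_{loc}$. For each $z$ the set $\{|U|\le t\}$ has measure $O((t+\delta)^{1/2})$, and $\eta^\sharp_Y$ and $Y\eta^\sharp$ are bounded. Hence $\eta^\sharp\to0$, and so $\eta\to0$.

\textbf{Step 3.} \emph{The case of fixed $\al$ and $|\psi|_{-1}\to0$.} Now $w\to0$ and $\Lambda^{-1}\eta\to0$. So the right side of \eqref{ens} tends to zero, and $\chi_\delta\om\to0$. Then $\|\nabla v\|+\|v\|\to0$ by \eqref{out}. Testing \eqref{Sq} with $\eta$ gives $\nabla\eta\to0$, and $\|\eta\|^2\le2\|Y\eta\|\|\eta_Y\|\to0$. This proves \eqref{fred}.

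\textbf{Step 4.} \emph{Conclusion.} For $j\le m$, the embedding $H^1_z\subset L^\infty_z$ gives
\[
|[\pa_z^j,\cL_s]\psi|_0\lesssim\al\sum_{l<j}|\pa_z^l\psi|_0 .
\]
Apply \eqref{fred} to $\al^{m-j}\pa_z^j\psi$ for $j=0,\dots,m$ in turn. This proves \eqref{fred} with the index $m$ in place of $0$.

If the asserted estimate failed, it would therefore fail on a fixed mode, along solutions with $\|\psi\|_m+|\varsigma|=1$ and data tending to zero. Such a sequence is compact in $|\cdot|_{m-1}$. Since $p_Y=\delta\cF^2-\delta^2Lv\to0$ in distributions, its limit solves the layer problem, and is zero. This contradicts \eqref{fred}. The same compactness proves the convergence statement. Solvability follows because each mode is a compact perturbation of the Stokes problem, and has index zero.
\end{proof}

We also record the nonlinear estimates. Let $m\ge4$, $b\le1$ and $\|\psi\|_m\lesssim1$. We use $H^1_Y\subset L^\infty_Y$, and the fact that one further derivative in $x$ or $z$ costs $\delta^{-1}$ in $L^2$. This gives
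\begin{equation}\label{NL}
|\cN|_m\lesssim\delta^{1/4}+\delta^3\|\nabla V\|_{L^2H^{m+1}} .
\end{equation}
Let $R[\psi]=\int\tau_{33}\,dy$. The weight $\jp Y$ and the factor $\delta$ in the second component of $\psi$ give
\begin{equation}\label{stress}
\begin{gathered}
\dv\tau_\perp=R[\psi]'(z)\,\boldsymbol\delta_0(y)\,e_3+\delta\dv\tau^\flat,\\
\|R[\psi]\|_{H^{m+1}}+\|\tau^\flat\|_{L^1H^m}+\|\dv\tau\|_{L^1H^{m-1}}\lesssim1,\\
\|\tau_\perp\|_{L^2H^{m+1}}\lesssim\delta^{-1/2},\qquad\|\dv\tau\|_{L^2H^m}\lesssim\delta^{-3/2}.
\end{gathered}
\end{equation}
All these expressions are bilinear, with coefficients that are integer powers of $b$. So the corresponding Lipschitz bounds in $\psi$, $V$ and $b\le\frac12$ hold as well.

\section{Estimates for zero modes}\label{s5}

\subsection{The lift-up operator}
On the spanwise mode $n\ge0$, consider the resolvent problem
\[
(\zeta-\Delta)V+\nabla\overline p=f,\qquad(\zeta-\Delta)S=2yV_2+f_1 .
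\]
By symmetry $V=0$ if $n=0$. Let $n_+=\max(n,1/H)$, $|\arg(\zeta+n_+^2/2)|\le\frac{3\pi}4$ and $\mathsf r=|\zeta|+n_+^2$. The $L^2$ resolvent bounds for the Stokes and Laplace operators, Agmon's inequality in $y$, and duality give
\begin{equation}\label{res0}
\begin{gathered}
\mathsf r^{3/4}\|V\|+\mathsf r^{1/4}\|\nabla V\|\lesssim\|f\|_{L^1},\qquad \mathsf r^{1/4}\|V\|\lesssim\|\tau\|_{L^1}\ \text{ if }f=\dv\tau,\\
n_+\|S\|_{L^\infty}+\|S_y\|_{L^\infty}\lesssim\mathsf r^{-3/4}n\|V\|+\mathsf r^{-1/4}\|f_1\|,\\
|S(0)|\lesssim\mathsf r^{-7/4}n\|V\|\ \text{ if }f_1=0 .
\end{gathered}
\end{equation}
Here $f$ may be a measure. We used $\|\pa_yV_2\|=n\|V_3\|$. The last bound follows from $|yV_2|\le|y|^{3/2}n\|V\|$ and the Green function, and is uniform in $H$.

For $f=-R'(z)\boldsymbol\delta_0(y)e_3$ and $f_1=0$, write $S(0,\cdot)=\widehat\cK(\zeta)R$. Let $\cK(T)$ be the inverse Laplace transform of this Fourier multiplier, with $\cK=0$ for $T\le0$.

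\begin{lemma}\label{lemK}
For $n\ge1$ and $q=(1+\zeta/n^2)^{1/2}$, uniformly in $H$,
\[
\widehat\cK_n(\zeta)=-n^{-3}\Big(\frac{3q+1}{4q^3(q+1)^3}+O\big(e^{-cH}|q|^{-11/2}\big)\Big).
\]
In particular $\widehat\cK(0)=-\frac18|\pa_z|^{-3}(1+O(e^{-cH}))$, and
\begin{equation}\label{Kt}
\|\cK(T)\|_{H^m\to H^{m+1}}+T^{1/2}\|\cK'(T)\|_{H^m\to H^m}\lesssim e^{-T/4},\qquad\cK(0+)=0 .
\end{equation}
\end{lemma}

\begin{proof}
By scaling we may take $n=1$, with $nH$ in place of $H$. On the whole line, $V_2=-(e^{-y}-e^{-qy})/(2\zeta)$ for $y>0$. Then $S(0)=2q^{-1}\int_0^\infty ye^{-qy}V_2\,dy$ is the stated main term.

Cut off the stream function for $|y|\ge H/2$. This leaves a force that is $O(e^{-cH})$ in $L^2$, uniformly in $\zeta$. So the correction to $V$ is $O(e^{-cH}|q|^{-2})$, and the last bound in \eqref{res0} applies. The change in the Green function for $S$ is smaller. Contour integration gives $|\cK_n^{(j)}(T)|\lesssim n^2T^{3/2-j}e^{-n^2T/3}$, which implies \eqref{Kt}.
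\end{proof}

\subsection{Control by initial rolls}
Let $\cH$ be the space of even functions in $H^{m+1}(\T)$ with mean zero. For $0<\rho<\frac18$ let $\mathcal Y=e^{-\rho T}C_0([0,\infty);\cH)$. Let $\mathcal Y_0$ be the closed span in $\mathcal Y$ of the functions $\cK(\cdot+T')R$, with $T'\ge0$ and $R\in\cH$. A \emph{free solution} is a solution of \eqref{mean} with zero right sides. Its \emph{trace} is the function $S(T,0,\cdot)$ for $T\ge0$.

\begin{lemma}\label{lemctrl}
Let $\mathfrak h\in\mathcal Y_0$ and $\eta>0$. For every sufficiently large $T_0$ there is a finite combination $V^{in}$ of Stokes eigenfunctions such that the free solution with $(V,S)(-T_0)=(V^{in},0)$ has trace within $\eta$ of $\mathfrak h$ in $\mathcal Y$.
\end{lemma}

\begin{proof}
The functions $\mathfrak h$ with this property for every $\eta$ form a closed subspace. So we may fix the mode $n\ge1$. The Stokes eigenfunctions have normal component
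\[
V^j=\frac{\sin p_jy}{\sin p_jH}-\frac{\sinh ny}{\sinh nH},\qquad p_j\cot p_jH=n\coth nH,
\]
and eigenvalues $a_j=n^2+p_j^2$. The even Dirichlet eigenfunctions are $\cos r_ly$ with $\cos r_lH=0$. Their eigenvalues $d_l=n^2+r_l^2$ differ from all the $a_j$. Hence the free solutions with a single exponent $a_j$ or $d_l$ span a dense set of states. It is enough to approximate their traces.

In the free solution with data $(V^j,0)$ at time zero, the coefficient of $e^{-d_lT}\cos r_ly$ is
\[
\frac{4}{H(a_j-d_l)}\int_0^HyV^j\cos r_ly\,dy=\frac{\pm4r_l}{H(a_j-d_l)}\Big(c_l+\frac H{a_j-d_l}+\frac{2n\coth nH}{(a_j-d_l)^2}\Big).
\]
The sign and $c_l$ do not depend on $j$. This is a rational function of $a_j$ whose only pole is $d_l$. Finitely many such functions are linearly independent on every infinite set. So finitely many rolls of arbitrarily high index can prescribe any finite number of these coefficients.

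We can therefore find pure roll data for which a given exponent is the smallest one present. Start them at time $-T_0$, multiply by the corresponding exponential of $T_0$, and let $T_0\to\infty$.
\end{proof}

\section{Travelling waves}\label{s6}

In this section we prove Theorem \ref{thm1}. Fix $m\ge4$.

\subsection{The limiting map}
Let $F\in\mathcal C$ and $p=(p_1,p_2)$ be as in \eqref{param}, and let $s=-k^{-1/2}W$. Fix a smooth $\theta\ge0$, not identically zero, supported in $(1,2)$ and extended by symmetry. By Lemma \ref{lemred} we can choose $\Theta$ so that the layer version of $\cL_s\psi_1+\varsigma\Theta=0$ has $\mathcal M=\varsigma\theta\,\mathsf m_L(W)$. We take $L$ so large that $\mathsf m_L(W(z))=1+O(k^6)$ in $C^2$. Let $w_0$ be the restriction of $-P'g_W(k^{1/4}Y)$ to $0<z<1$, divided by its squared norm.

The normalized pressure of a layer solution with $\ell_0=1$ is then $P+\varsigma P_\theta$. Here $P_\theta$ solves the forced equation and vanishes on $[0,1]$. By \eqref{Jout}, $P_\theta(\pi)$ is a positive number of order one, up to $O(k^6)$. The boundary condition at $\pi$ gives
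\[
\varsigma=-P(\pi)/P_\theta(\pi).
\]
For $\ell_0=0$ the same computation gives only the trivial solution. With Lemma \ref{lemres}, this verifies the hypothesis of Proposition \ref{propres}. By \eqref{disp} we have $|\varsigma|\lesssim k^{1/2}$, and
\begin{equation}\label{signs}
\begin{aligned}
(p_2-1)\Re\varsigma&>0\quad\text{if }p_2=1\pm k^{1/2},\\
(p_1-1)\Im\varsigma&<0\quad\text{if }p_1\in\{\tfrac12,2\}.
\end{aligned}
\end{equation}

The stress $R^0=2\int|w|^2dY$ is a positive multiple of $G(W)|P'+\varsigma P_\theta'|^2$. Write
\[
-k^{1/2}\widehat\cK(0)R^0=A^0F^0+\text{const},\qquad F^0(0)=0,\quad (F^0)''(0)=2 .
\]
By Lemmas \ref{lemR} and \ref{lemK}, $A^0>0$, and $F^0-\mathcal T(F^{3/2})\to0$ in $H^5$ uniformly as $H\to\infty$. We now fix $H$ so large that all the lemmas of Section \ref{s3} hold and $F^0$ satisfies \eqref{cone} with a uniform margin. This is possible by Lemma \ref{lemcone}.

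For this $H$, a bound for $F$ in $H^j$ gives a bound for $F^0$ in $H^{j+3}$. So we may add constraints $\|F\|_{H^j}\le K_j$ to $\mathcal C$, for $j=6,\dots,m+1$ in turn, and keep the margin.

\subsection{The fixed point}
Consider the set of $(F,p,\mu,S^\flat,V)$ with $F,p$ as above and
\[
K^{-1}\le\mu\le K,\qquad S^\flat|_{y=0}=0,\quad\|S^\flat\|_{\cS^m}\le K',\qquad\|\nabla V\|_{L^2H^{m+1}}\le\delta^{-3/4}.
\]
It is convex, and compact in the $L^2$ topology. Put $s=S^\flat-k^{-1/2}W$. By compactness, the conclusions of Proposition \ref{propres} are uniform on this set. By \eqref{NL} and the contraction principle, we can solve \eqref{bord} with $\ell_0=1$ and $\cF=-\cN(\psi,V,b)$. The solution satisfies
\[
\|\psi_1\|_m\lesssim1,\qquad\sum_{n\ge2}\|\psi_n\|_m\lesssim\delta^{1/4}.
\]
As $\delta\to0$, $\varsigma$ tends to its layer value and $R[\psi]-R^0\to0$ in $H^m$, uniformly.

Let $(V^+,S^+)$ solve the stationary form of \eqref{mean}, with $\mu,\tau,V,s$ on the right sides. The energy estimate and \eqref{stress} give $\|\nabla V^+\|_{L^2H^{m+1}}\lesssim\delta^{-1/2}$. By \eqref{res0} and \eqref{stress}, $S^+$ differs by $o(1)$ in $\cS^m$ from the streak produced by the force $-\mu(R^0)'\boldsymbol\delta_0e_3$. Write
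\[
k^{1/2}\big(S^+(0,0)-S^+(0,z)\big)=A^+F^+(z),\qquad (F^+)''(0)=2 .
\]
Then $F^+=F^0+o(1)$ in $H^{m+1}$, and $A^+=\mu A^0+o(1)$. We send our point to
\[
\big(F^+,\ p^+,\ \mu A/A^+,\ S^+-S^+(0,\cdot),\ V^+\big),
\]
where $p^+$ is the point of the parameter rectangle nearest to $(p_1+\Im\varsigma,\ p_2-\Re\varsigma)$.

Choose $K$ large, then $K'$ large, then $\delta$ small. The set is mapped into itself. The map is continuous, since each of its steps is uniquely solvable and stable under weak limits. Schauder's theorem gives a fixed point.

By \eqref{signs}, $p$ is interior at the fixed point, so $\varsigma=0$. Also $A^+=A$. So $s=S^+-\mathsf c$, with the constant $\mathsf c=S^+(0,0)-k^{-1/2}\la$. We have found a stationary solution of \eqref{wave}--\eqref{mean}. By elliptic regularity it gives a smooth travelling wave.

It remains to check its size. The bounds on $c$, $\bu_{\neq}$ and $y\bu_{\neq}$ follow from \eqref{ansatz} and $\ell(\psi_1)=1$. By \eqref{res0} and \eqref{stress}, $\|V\|+\|S\|_{H^2}\lesssim1$ and $\|V\|_{H^2}\lesssim\delta^{-3/2}$. The function $S$ is uniformly Lipschitz, and its oscillation at $y=0$ is bounded below. So $\|S\|\gtrsim1$, and then $\|V\|\gtrsim1$ by \eqref{mean}. Finally, the Stokes estimate gives
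\[
\ep^2\|\bu_{\neq}\|_{H^2}\lesssim\|y\,\pa_x\bu_{\neq}\|+\ep^{7/2}\lesssim\ep^3 .
\]
This proves Theorem \ref{thm1}. \qed

\section{The amplitude equation}\label{s7}

Let $R_0\in H^{m+4}(\T)$ be even. Let $R_1$ be a bounded linear map from $\cH$ to the even functions in $H^{m+1}$, and let $\sigma_1\in\cH^*$. All are real, and we assume
\[
c_*:=\tfrac34\sigma_1(R_0'')\ne0 .
\]
In this section $T$ lies on a circle of any length at least $1$, and norms are suprema over $T$. Let $\beta(T)>0$ satisfy $|\beta^{(j)}|\le\beta$ for $j\le3$. Put $\cK_\rho=e^{\rho T}\cK$ and $a^\flat=(1+\pa_T)^{-5/2}a$. Let $\mathcal Q$ be the set of continuous pairs $(a,\varphi)$, with values in $\R\times\cH$, such that
\[
\|a^\flat\|+\|\varphi\|\le1,\qquad|a|\le\ep^{-1},\qquad1+\beta a\ge0 .
\]
The average of $a$ against a smooth bump of width $l\le1$ is then $O(l^{-5/2})$. By positivity, $1+\beta a$ has bounded mass on unit intervals when $\beta\le1$.

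\begin{proposition}\label{propamp}
For all but finitely many $\rho\in(0,\frac18)$ there is $\eta_0>0$ with the following property. Let $\ep,\beta\le\eta_0$. Let $E=(E_1,E_2)$ map $\mathcal Q$ continuously into the continuous functions with values in $\cH\times\R$. Assume that $\|E\|\le\eta_0$ and that $E_1$ is compact. Then there is $(a,\varphi)\in\mathcal Q$ such that $\mu=1+\beta a>0$ and
\begin{equation}\label{amp}
\varphi=\cK_\rho*(aR_0+\mu R_1\varphi)+E_1,\qquad\ep\mu'=\beta\Sigma\mu,\qquad\Sigma=\sigma_1\varphi+E_2 .
\end{equation}
\end{proposition}

\begin{proof}
\textbf{Step 1.} \emph{Choice of $\rho$.} By Lemma \ref{lemK}, $\zeta^{5/2}\widehat\cK(\zeta)R_0=\frac34R_0''+O(|\zeta|^{-1/4})$ in a sector. Hence
\begin{equation}\label{split}
\cK_\rho*(aR_0)=\tfrac34a^\flat R_0''+k_0*a^\flat,\qquad k_0\in L^1(\R_+;\cH).
\end{equation}
The maps $(a,\varphi)\mapsto(\varphi-\widehat\cK(\zeta)(aR_0+R_1\varphi),\ \sigma_1\varphi)$ form an analytic Fredholm family on $\Re\zeta>-\frac12$. They are invertible for large $|\zeta|$, because $c_*\ne0$. So they are singular at only finitely many points with $\Re\zeta\ge-\frac18$. We take $\rho$ so that none of these lies on $\Re\zeta=-\rho$.

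\textbf{Step 2.} \emph{A homotopy.} For $0\le\vartheta\le1$, take $(\theta,\varphi)$ as unknowns and put $\mu=e^{\vartheta\beta\theta}=1+\vartheta\beta a$. For $\vartheta=0$ this means $a=\theta$. Replace $E$ by $\vartheta E(\vartheta a,\varphi)$, and the second equation of \eqref{amp} by $\ep(\beta\theta)'=\beta\Sigma$. After inverting $1+\ep\pa_T$, this is a compact fixed point problem on the set where
\[
\|a^\flat\|+\|\varphi\|<1,\qquad|a|+|\theta|<\ep^{-1}.
\]
It is linear for $\vartheta=0$. By the Leray--Schauder theorem, it is enough to exclude solutions on the boundary of this set. Suppose that they exist along a sequence with $\eta_0\to0$. By \eqref{split} and \eqref{Kt},
\begin{equation}\label{equi}
\varphi=\tfrac34a^\flat R_0''+\varphi_1+o(1),\qquad\Sigma=c_*a^\flat+\sigma_1\varphi_1+o(1),
\end{equation}
where $\varphi_1$ is equicontinuous, with values in a fixed compact set.

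\textbf{Step 3.} \emph{Blow-up.} Around an arbitrary sequence of times $T'$, put
\begin{gather*}
l=\max\big(\ep^{2/7},(\vartheta\beta(T'))^{2/5}\big)\to0,\qquad t=(T-T')/l,\\
\ep_1=\ep l^{-7/2},\qquad\beta_1=\vartheta\beta(T')l^{-5/2},\qquad\mathsf a=l^{5/2}a,\qquad Z=\frac{\ep\beta\theta}{l\beta(T')} .
\end{gather*}
Then $\max(\ep_1,\beta_1)=1$, $\mathsf a=(l+\pa_t)^{5/2}a^\flat$, and $Z_t=(1+o(1))\Sigma$ on bounded sets of $t$. By averaging, every interval of length $L$ contains a point where $|\mathsf a|\lesssim L^{-5/2}$. For large $L$, also $|Z|\lesssim L^{-5/2}$ there. So $Z$ is bounded.

If $\ep_1=1$, it follows that $\mathsf a$ is bounded. If $\beta_1=1$, positivity bounds the mass of $\mathsf a$ on unit intervals. Since $\log\mu$ is then $O(1/\ep_1)$-Lipschitz, $|\mathsf a|\lesssim1/\ep_1$. In both cases $|a|+|\theta|\lesssim l/\ep$. Our solutions therefore satisfy
\begin{equation}\label{bdry}
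\|a^\flat\|+\|\varphi\|=1 .
\end{equation}

The mass bound makes $a^\flat$ bounded in $C^{3/2}_{loc}$ as a function of $t$. Along a subsequence, $\Sigma$ and $Z$ converge locally uniformly, and $\mathsf a$ converges to a measure with uniformly bounded local mass. By \eqref{equi}, the limits satisfy
\begin{equation}\label{lim}
\pa_t^{5/2}\Sigma=c_*\mathsf a,\qquad\ep_1\mathsf a_t=\Sigma+\beta_1\Sigma\mathsf a,\qquad Z_t=\Sigma
\end{equation}
on $\R$. The functions $\Sigma$ and $Z$ are bounded, and hence so are $\pa_t^{1/2}\Sigma$ and $\pa_t^{3/2}\Sigma$.

\textbf{Step 4.} \emph{The limit $\Sigma$ vanishes.} If $\beta_1=0$, then $\pa_t^{7/2}\Sigma=c_*\Sigma$. Since $(i\xi)^{7/2}$ is not real for $\xi\ne0$, $\Sigma$ is constant, and therefore zero.

Let $\beta_1>0$ and $\chi_R=\chi(t/R)$. The second equation in \eqref{lim} gives
\[
\beta_1\int\chi_R^2\Sigma\,\mathsf a=\int(\chi_R^2)_tZ+O(R^{-5/2}).
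\]
Taylor's formula in the kernel of $\pa_t^{5/2}$, which is a multiple of $t_+^{-7/2}$, gives
\[
[\pa_t^{5/2},\chi_R]\Sigma=\tfrac52\chi_R'\,\pa_t^{3/2}\Sigma+\tfrac{15}8\chi_R''\,\pa_t^{1/2}\Sigma+O(R^{-5/2})=O(R^{-1}).
\]
Since $\Re(i\xi)^{5/2}=-2^{-1/2}|\xi|^{5/2}$, we obtain, for either sign of $c_*$,
\begin{equation}\label{liou}
\|\chi_R\Sigma\|_{\dot H^{5/4}}^2\lesssim R^{-1}\int_{|t|\le2R}(|\Sigma|+|Z|)+R^{-5/2}.
\end{equation}
The right side is bounded. Hence the translates of $\Sigma$ at $\pm\infty$ accumulate only at constants. These constants vanish, because $Z$ is bounded. So $\Sigma\to0$ at $\pm\infty$. As $Z$ is small somewhere on every long interval, $Z\to0$ at $\pm\infty$ too. Now the right side of \eqref{liou} tends to zero, and $\Sigma=0$.

\textbf{Step 5.} \emph{Return to the slow time.} The times $T'$ were arbitrary, so $\|\Sigma\|\to0$. By \eqref{equi}, $a^\flat$ and $\varphi$ are then equicontinuous up to $o(1)$. Translate to a time where $|a^\flat|+\|\varphi\|_\cH\ge\frac12$, which exists by \eqref{bdry}, and pass to the limit. Since $\mu\to1$ weakly, with bounded local mass, we get a nonzero tempered solution of
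\[
\varphi=\cK_\rho*(aR_0+R_1\varphi),\qquad\sigma_1\varphi=0
\]
on $\R$. By Step 1 its Fourier transform vanishes, which is a contradiction.
\end{proof}

\section{Transition to the travelling wave}\label{s8}

In this section we prove Theorem \ref{thm2}. Fix $m\ge10$, to be chosen in terms of $N$. Let $(S_*,V_*,\psi_*,\mu_*,\mathsf c_*)$ be the solution of Section \ref{s6}, constructed with $2m$ in place of $m$. Put $s_*=S_*-\mathsf c_*$.

It is enough to show that every sequence $\nu\to0$ has a subsequence on which the theorem holds with some constant $C$. So we assume that $F$, $p$ and $\mu_*$ converge. In the limit $P(\pi)=0$. We write the formulas for $\mu_*=1$; in general $\mu$, $R_0$ and $R_1$ carry a constant factor.

\subsection{The response of the wave}
We now use \eqref{bord} with $s=s_*$, $\Theta=\psi_{*1}$ and $\ell_0=0$. Take $\cF_1=-(\cL_{s_*+\varphi}-\cL_{s_*})\psi_{*1}$, with $\varphi\in\cH$. The layer version of this problem is the linearization of \eqref{layer} in the direction $\varphi+\varsigma/(ik)$ of $s$.

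Add $t$ times a solution of it to the neutral mode. The sum solves the perturbed problem \eqref{layer} with a force $O(t^2)$. By Lemma \ref{lemred}, its pressure therefore obeys the linearization of \eqref{ODE}. Multiplying that equation by $P$ and integrating gives
\[
\int_0^\pi I'(W)\,\mathfrak p\,(ik\varphi+\varsigma)\,dz=0 .
\]
By Lemma \ref{lemfeed}, $\varphi=0$ forces $\varsigma=0$, and then $\ell_0=0$ forces $\psi_1=0$. So Proposition \ref{propres} applies.

Let $R_0$ be the limit of $R[\psi_*]$ in $H^{2m}$. Let $R_1\varphi$ be the limit of the first variation of $R[\psi]$, and let $\sigma_1\varphi$ be the limit of $2\Re\varsigma$. The convergence to $R_1\varphi$ holds in $H^m$. Both limits are uniform on bounded sets of $\cH$. By Lemma \ref{lemfeed} again, $\sigma_1(R_0'')\ne0$. We fix $\rho<(4H)^{-2}$ and $\eta_0$ as in Proposition \ref{propamp}.

\subsection{The energy of the wave and the initial rolls}
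We shall choose $\beta_0$ small, then $T_1$ small, then $T_0$ large, and finally $\delta$ small. Let $T_*=m\rho^{-1}|\log\delta|$, and $\beta=\beta_0e^{-\rho T}$ on $[-2,T_*]$. Extend $\beta$ to a longer circle, as in Section \ref{s7}, with $\beta\le2\beta_0$.

For $(a,\varphi)\in\mathcal Q$ and $T\le T_*$, the true energy of the wave will be
\[
\mu=\chi_0^2\,e^{-\Xi/\ep}(1+\beta a).
\]
Here $\chi_0$ is a smooth cutoff, equal to $0$ for $T\le T_1/4$ and to $1$ for $T\ge T_1/2$. The function $\Xi$ is smooth and nonincreasing, with $\Xi(T_1/2)>0$, $\Xi=0$ for $T\ge T_1$, and $|\Xi'|\le\beta_0^2$. Thus the wave is exponentially small until $T_1/2$.

The effect of the fictitious past is
\[
\mathfrak h=\beta\,\cK_\rho*\big(aR_0+(1+\beta a)R_1\varphi\big)-\cK*\big((\mu-1)R_0+\mu\beta R_1\varphi\big).
\]
The two integrands agree at times in $[T_1,T_*]$. So $\mathfrak h$ is an integral over times $T'\le T_1$, and this defines it for all $T\ge0$.

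For $T'\in[0,T_1]$, replace $\cK(T-T')$ by $\cK(T)$. By \eqref{Kt} this costs $O(T_1^{1/2})$ in $\mathcal Y$. The result lies in $\mathcal Y_0$, is equicontinuous, and is $O(e^{-T/4})$ in $H^{m+2}$. To see this, use the mass bound for $1+\beta a$; for the term $aR_0$ at times $T'\le-1$, use instead the bound on $a^\flat$ and the smoothness of $\cK$. So $\mathfrak h$ is within $O(T_1^{1/2})$ of a fixed compact subset of $\mathcal Y_0$.

Apply Lemma \ref{lemctrl} to a finite net of this set, and use a partition of unity. We obtain $T_0>2$ and rolls $V^{in}(a,\varphi)$, continuous in $(a,\varphi)$, whose free trace is within $\beta_0^2$ of $\mathfrak h$ in $\mathcal Y$. These rolls lie in a bounded finite-dimensional set of smooth fields, independent of $\delta$.

\subsection{The remaining unknowns}
A tilde denotes the difference from the travelling wave. Let $\iota>0$ be a small absolute constant. Let $\Pi$ be the projection onto the modes $n\le m$ and the spanwise frequencies up to $\delta^{-\iota}$. Put $\pa=\ep\pa_T$. Let $\mathsf M$ be a mollifier in $T$, of width $\ep\delta^{-1/10}$, with compact support and $m$ vanishing moments. Let $\chi_1$ be a cutoff in $(0,T_*)$, equal to $1$ on $[T_1/4,T_*-1]$, with derivatives bounded independently of $\delta$.

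Given $\cG=\Pi\cG$ on $[0,T_*]$ with $|\cG|_m\le K\beta$, let $(\tilde\psi,\varsigma)$ solve \eqref{bord} with $\cF=\cG$ at each time. Let $(V,S)$ solve \eqref{mean} with the stress of $\psi=\psi_*+\tilde\psi$, and with $(V,S)(-T_0)=(V^{in},0)$. Put $s=s_*+\beta\varphi+\tilde S-\tilde S(0,\cdot)$. We solve
\begin{equation}\label{slave}
\begin{aligned}
\cG_n=-\Pi\Big[&\chi_1\pa\mathsf M\tilde\psi_n+(\cL_s-\cL_{s_*})\psi_n+\varsigma(n\psi_n-\mathbf 1_{n=1}\psi_{*1})\\
&+\cN_n(\psi,V,b)-\cN_n(\psi_*,V_*,b_*)\Big].
\end{aligned}
\end{equation}

\begin{lemma}\label{lemslave}
For a suitable $K$, equation \eqref{slave} has a unique solution with $|\cG|_m\le K\beta$, continuous in $(a,\varphi)\in\mathcal Q$. Let $\tilde S_0$ be the mean-zero part of $\tilde S(0,\cdot)$. On $[0,T_*]$,
\begin{equation}\label{errs}
\big\|\beta^{-1}\tilde S_0-\cK_\rho*\big(aR_0+(1+\beta a)R_1\varphi\big)\big\|_\cH+\big|2\beta^{-1}\Re\varsigma-\sigma_1\varphi\big|\le C\beta_0+o(1).
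\end{equation}
The constants $K$ and $C$ do not depend on $\beta_0$, $T_1$ or $T_0$.
\end{lemma}

\begin{proof}
We write $\lessapprox$ for $\lesssim$ up to a factor $\delta^{-C'\iota}$ with $C'$ absolute. Its implicit constants may depend on $\beta_0,T_1,T_0$. For $T<0$ we read $\beta$ as $\beta_0$. Since $\cG=\Pi\cG$, we have $\|\tilde\psi\|_{m+4}\lessapprox\beta$. So the loss of a few derivatives in $z$ is harmless. Also $b\lesssim\delta^{1/2}$ and $|b-b_*|\lesssim\delta^{1/2}\beta$.

\textbf{Step 1.} \emph{Convolutions.} A bound $\mathsf r^{-j}$ in \eqref{res0} gives a kernel with $|\mathsf k^{(i)}(T)|\lesssim T^{j-1-i}e^{-2\rho T}$. Split it dyadically. The piece at scale $l\le1$ contributes $\beta l^j\min(\ep^{-1},l^{-5/2})$ when it acts on $\mu-1$. It contributes $l^j\min(\ep^{-1},l^{-1})$ when its modulus acts on $\mu$. For $0<j<\frac52$ we get
\begin{equation}\label{conv}
|\mathsf k*(\mu-1)|\lesssim\beta\ep^{-1+2j/5},\qquad(e^{\rho T}|\mathsf k|)*\mu\lesssim\ep^{-\max(1-j,0)} .
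\end{equation}
For $j\ge1$, the second bound is simply the mass bound.

\textbf{Step 2.} \emph{The zero modes.} Write $\mu\tau-\tau_*=(\mu-1)\tau_*+\mu\tilde\tau$. We measure $V$ and $\nabla V$ in $L^2H^{m+2}$, and $S$ in $\cS^{m+1}$. By \eqref{stress}, \eqref{res0} and \eqref{conv} with $j=\frac34,\frac14,\frac32$, the linear part of \eqref{mean} satisfies
\begin{equation}\label{meanb}
\begin{gathered}
\|V\|\lessapprox\ep^{-1/4},\qquad\|S\|\lessapprox1,\\
\|\tilde V\|\lessapprox\beta\ep^{-7/10},\qquad\|\nabla\tilde V\|\lessapprox\beta\ep^{-9/10},\qquad\|\tilde S\|\lessapprox\beta\ep^{-2/5}.
\end{gathered}
\end{equation}
Under these bounds, the other terms of \eqref{mean} differ from their values on the travelling wave as follows:
\begin{itemize}
\item $\ep V\otimes V$ by $\lessapprox\ep^{1/20}\beta$ in $L^1_y$;
\item $\ep V\cdot\nabla S$ by $\lessapprox\ep^{3/10}\beta$ in $L^2_y$;
\item $\ep^2\mu\dv\tau$ by $\lessapprox\ep^{1/4}\beta$ in $L^2_y$.
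\end{itemize}
For $\nabla\tilde V$ we treat $\ep V\cdot\nabla V$ as a force in $L^1_y$, with the small factor $\ep\|V\|$. By \eqref{res0}, the terms quadratic in $(V,S)$ lose no derivative. So \eqref{mean} is solved by contraction, and \eqref{meanb} holds for its solution.

The term $\delta\dv\tau^\flat$ acts on $S(0,\cdot)$ with $j=2$, and contributes $\lessapprox\ep^{3/10}\beta$. Hence, for small $\iota$,
\begin{equation}\label{trace}
\tilde S_0=\text{free trace}+\cK*\big(\mu R[\psi]-R[\psi_*]\big)+o(1)\beta .
\end{equation}

\textbf{Step 3.} \emph{The non-zero modes.} We have $|\tilde S(\delta Y)-\tilde S(0)|\le\delta|Y|\|\tilde S_y\|_{L^\infty}$, and $\|\psi\|_m$ carries the weight $\jp Y$. So this part of $s$ contributes $\lessapprox\ep^{1/10}\beta$ to \eqref{slave}. The time derivative contributes $O(\delta^{1/10}\beta)$. By \eqref{NL} and \eqref{meanb}, the difference of the terms $\cN$ is $O(\delta^{1/4}\beta)$, and so is $\varsigma\psi_{*n}$ for $n\ge2$. The right side of \eqref{slave} is therefore
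\[
-\beta\,\mathbf 1_{n=1}\Pi(\cL_{s_*+\varphi}-\cL_{s_*})\psi_{*1}+O(K^2\beta^2)+o(1)\beta .
\]
The same estimates for differences give the Lipschitz constant $O(K\beta_0)+o(1)$. So \eqref{slave} is a contraction.

Its solution has $2\Re\varsigma=\beta\sigma_1\varphi$, and $R[\psi]-R[\psi_*]=\beta R_1\varphi$ in $H^m$, both up to $(C\beta_0+o(1))\beta$. Insert the latter in \eqref{trace}; by \eqref{Kt}, $\cK$ gains one derivative. By \eqref{split}, we may replace $R[\psi_*]$ by $R_0$ in the term with $\mu-1$. The choice of $V^{in}$ now gives \eqref{errs}.
\end{proof}

On $[0,T_*]$, let $E_1$ be the first expression inside the norms in \eqref{errs}, and let
\[
E_2=\beta^{-1}(2\Re\varsigma+\Xi')-\sigma_1\varphi .
\]
Extend both to the circle by linear interpolation. For fixed $\delta$, $E_1$ is bounded in $H^{m+2}$ and equicontinuous in $\cH$, so it is compact. For small $\beta_0$ and $\delta$ we have $\|E\|\le\eta_0$. Proposition \ref{propamp} gives $(a,\varphi)$ such that, on $[0,T_*]$,
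\begin{equation}\label{closed}
\beta\varphi=\tilde S_0,\qquad\pa\log b^\sharp=2\Re\varsigma,\qquad b^\sharp:=\delta^{5/2}e^{-\Xi/\ep}(1+\beta a)<1 .
\end{equation}
Put $\mathsf c=\mathsf c_*+\tilde S(0,\cdot)-\tilde S_0-\Im\varsigma/k$, and define $\bu$ by \eqref{ansatz}. Then \eqref{mean} holds exactly. For $T\ge T_1/2$, \eqref{slave} would be exactly \eqref{wave} if $\Pi$, $\mathsf M$ and $\chi_1$ were absent.

\subsection{The size of the force}

\begin{lemma}\label{lemsmooth}
For $1\le j\le m+1$ we have $|\pa^j\cG|_m\lesssim\delta^{(j+1)/5}$.
\end{lemma}

\begin{proof}
By \eqref{slave} and \eqref{closed}, $\cG$ is as smooth in $T$ as $(S,V,b)$, and these are smoother than $\cG$. So all are smooth. For $-1\le T\le T_1/4$ there is no wave, and the $T$-derivatives of $(V,S)$ are uniformly bounded by parabolic smoothing.

We use induction on $j$. Once the case $j=1$ is known, $|\pa^2\log b^\sharp|\lesssim\delta^{2/5}$. Since $\log b^\sharp<0$, Taylor's formula gives $|\Re\varsigma|\lesssim\delta^{1/5}|\log b^\sharp|^{1/2}$. Near $T=0$ and $T=T_*$ this is immediate, because there $b^\sharp$ is exponentially small or $\beta\lesssim\delta^m$. By \eqref{closed} and the induction hypothesis,
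\[
|\pa^i\mu|\lessapprox\delta^{\min(i,j-1)/5}(1+\mu),\qquad i\le j .
\]
For $j=1$ this follows from \eqref{closed} alone. In particular $|\pa^jb|\lessapprox\delta^{1/2+(j-1)/5}$.

Now differentiate \eqref{mean}, and use the second bound in \eqref{conv}. In the linear part of $S$, put one derivative on the kernel. This lowers its order from $\frac32$ to $\frac12$ and gives the factor $\ep\cdot\ep^{-1/2}=\delta$. The nonlinear terms carry the factors $\ep\|V\|^2$, $\ep\|V\|$ and $\ep^2\delta^{-3/2}\mu$, each $\lessapprox\delta^{1/2}$. Therefore
\[
\|\pa^jS\|+\delta^3\|\pa^j\nabla V\|\lessapprox\delta^{1/2}\big(\delta^{(j-1)/5}+\sup_T|\pa^j\cG|_m\big).
\]
Finally, differentiate \eqref{slave} $j$ times. The terms containing $\pa^j\cG$ have small coefficients and are absorbed. Products of lower derivatives are $\lessapprox\delta^{(j+2)/5}$, and each derivative of $\chi_1$ gives a factor $\ep$. Since $\frac12+\frac{j-1}5>\frac{j+1}5$, the claim follows for small $\iota$.
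\end{proof}

Let $f$ be the residual of $\bu$ in the Navier--Stokes equations, for $T\le T_*-1$. It vanishes for $T\le T_1/4$, and is exponentially small for $T\le T_1/2$. After that it has three parts:
\begin{itemize}
\item the term $\pa(1-\mathsf M)\tilde\psi$, which is $O(\delta^{m/10})$ by Lemma \ref{lemsmooth};
\item the high spanwise frequencies of the bracket in \eqref{slave}, which are $O(\delta^{\iota m})$ in $L^2$;
\item the modes $n>m$, which carry the factor $b^{n/2}\lesssim\delta^{m/4}$.
\end{itemize}
So $\|f\|_{L^2}\lesssim\delta^{\iota m}$.

Now regard \eqref{bord}, \eqref{mean} and their time derivatives as Stokes and Poisson problems, with the time derivatives on the right side. The usual elliptic bootstrap bounds $\bu$, $\pa_t\bu$ and $f$ in $H^{N+3}$ by $C\delta^{-C_N}$ for $T\ge0$. The exponent $C_N$ depends only on $N$.

On $[T_*-2,T_*-1]$ we have $\beta\lesssim\delta^m$. There $\bu$ differs from a translate of the travelling wave by $O(\delta^{m-C})$ in $L^2$, with $C$ absolute. We pass from $\bu$ to this translate by a cutoff in time, and include the resulting error in $f$. From then on $f=0$. By interpolation, $\|f\|_{H^N}\le\nu^N$ in the original variables, if $m$ is large in terms of $N$ and $\nu$ is small.

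Finally, take $T=-T_0$ as the initial time. Before undoing the fixed rescaling, the initial velocity is $(0,\ep^3V^{in})$. Hence $\|\bu_0\|_{H^N}\le C\nu^{3/2}$. The force stops after a time $O((T_0+T_*)/\nu)=O(\nu^{-1}|\log\nu|)$. The field we have built is a global strong solution of \eqref{NS}, and strong solutions are unique. This proves Theorem \ref{thm2}. \qed

\end{document}
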